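\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Rp}{\mathcal{R}^{+}}
\title{EXOTIC $S^{2}\times S^{2}$-BUNDLES AFTER ARBITRARILY MANY STABILIZATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Lin proved that an exotic diffeomorphism of $K3\#K3$ survives one stabilization. We show that for bundles of closed simply connected 4-manifolds, no fixed number of stabilizations is enough. We construct a smooth $S^{2}\times S^{2}$-bundle over $\RP^{\infty}$ that is topologically isomorphic to a linear bundle, and becomes smoothly isomorphic to it after one connected sum with $\CP$. Yet for every $n$, the two bundles remain distinct over $\RP^{2n+8}$ after $n$ stabilizations by $S^{2}\times S^{2}$. As an application, the space of positive scalar curvature metrics is not contractible on $\CP$, on $S^{2}\times S^{2}$, or on any nonempty connected sum of copies of $\CP$, $\CPb$ and $S^{2}\times S^{2}$ that is spin or has nonzero signature.
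\end{abstract}

\section{Introduction}
By a theorem of Wall \cite{Wall}, homeomorphic closed simply connected 4-manifolds become diffeomorphic after finitely many stabilizations, that is, connected sums with $S^{2}\times S^{2}$. Similar theorems hold for diffeomorphisms and for embedded surfaces. They give no bound on the number of summands. Some of what is known about this number is as follows.
\begin{itemize}
\item Homologous surfaces of equal genus with simply connected complements become isotopic after one stabilization if they are not characteristic. In the characteristic case, one twisted stabilization (a sum with $\CP\#\CPb$) suffices \cite{AKMRS}.
\item Kronheimer and Mrowka \cite{KM} showed that the Dehn twist on the neck of $K3\#K3$ is exotic. Lin \cite{Lin} showed that it survives one stabilization.
\item For 4-manifolds with boundary, there are exotic contractible manifolds \cite{Kang} and exotic surfaces \cite{HKM} that survive one stabilization.
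\end{itemize}
Lin's theorem can be read as a statement about a bundle of closed simply connected 4-manifolds over the circle. Like the surfaces of \cite{AKMRS}, this bundle is trivialized by one twisted stabilization. We allow other bases and ask the following.

\begin{ques}\label{q}
Suppose that two bundles of closed simply connected 4-manifolds are topologically isomorphic, and smoothly isomorphic after one twisted stabilization. Does a fixed number of ordinary stabilizations make them smoothly isomorphic?
\end{ques}

Our bundles come from involutions. Given an involution $\tau$ on $X$, put
$$E(X,\tau)=(S^{\infty}\times X)/\big((x,p)\sim(-x,\tau p)\big)\longrightarrow\RP^{\infty}.$$
A fixed point of $\tau$ gives a section, and an equivariant connected sum gives a fiberwise connected sum along sections. We use the following models.
\begin{itemize}
\item $\bS$ is $S^{2}\times S^{2}$, with the rotation by $\pi$ of the second factor.
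\item $\bP_{+}$ and $\bP_{-}$ are $\CP$ and $\CPb$, with $[z_{0}:z_{1}:z_{2}]\mapsto[z_{0}:z_{1}:-z_{2}]$.
\end{itemize}
These involutions are isometries isotopic to the identity. In particular $E(\bS)$ is a linear bundle with trivial monodromy on homology. A \emph{stabilization} is a fiberwise sum with $E(\bS)$. (The product bundle cannot be used, since the vertical tangent bundle is nontrivial along the section.)

\begin{thm}[Main Theorem]\label{thm:main}
There is a smooth bundle $E\to\RP^{\infty}$ with fiber $S^{2}\times S^{2}$, equipped with a section, that has the following properties. Write $E'=E(\bS)$.
\begin{enumerate}
\item $E$ and $E'$ are isomorphic as topological bundles.
\item $E\#E(\bP_{\pm})$ and $E'\#E(\bP_{\pm})$ are smoothly isomorphic, for either sign. Hence one twisted stabilization makes $E$ and $E'$ smoothly isomorphic.
\item For every $n\geq0$, the $n$-fold stabilizations of $E$ and $E'$ are \textbf{not} smoothly isomorphic over $\RP^{2n+8}$. The second has a fiberwise metric of positive scalar curvature over this base, and the first does not.
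\end{enumerate}
\end{thm}

So the answer to Question \ref{q} is no. We know of no earlier exotic phenomenon on closed simply connected 4-manifolds that is removed by a connected sum with $\CP$ but by no fixed number of stabilizations. Watanabe's exotic disk bundles \cite{Wat} are of a different kind: their invariants depend only on the formal smooth structure \cite{LX}, and they carry fiberwise metrics of positive scalar curvature \cite{BW}.

The obstruction in (3) has a consequence that does not mention bundles. Let $\Rp(X)$ be the space of metrics of positive scalar curvature on $X$. For closed oriented 3-manifolds it is empty or contractible \cite{BaKl}. For spin manifolds of dimension at least six it is empty or has many nontrivial homotopy groups \cite{BERW}. In dimension four, Ruberman \cite{Rub} found disconnected examples, and higher homotopy was detected in \cite{Konno,BarK,AR}. Those results concern connected sums with many summands. Very recently, Kang, Park and Taniguchi \cite{KPT} found an exotic diffeomorphism of $S^{4}$ and studied positive scalar curvature on $S^{4}$.

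\begin{thm}\label{thm:psc}
Let $X$ be a nonempty connected sum of copies of $\CP$, $\CPb$ and $S^{2}\times S^{2}$. Assume that $X$ is spin or has nonzero signature, and put $b=\min(b^{+}(X),b^{-}(X))$. Then no nonempty subspace of $\Rp(X)$ invariant under orientation-preserving diffeomorphisms is $(2b+5)$-connected. In particular, $\Rp(X)$ is not contractible.
\end{thm}

For example, the spaces of metrics of positive scalar, Ricci or sectional curvature on $\CP$ are not 5-connected. The spaces of metrics of positive scalar or Ricci curvature on $S^{2}\times S^{2}$ are not 7-connected. To our knowledge, it was not known that $\Rp(\CP)$ and $\Rp(S^{2}\times S^{2})$ are noncontractible.

Here is an outline of the proof. Miyazawa \cite{Mi} constructed an involution on a homotopy 4-sphere $\Sigma$ whose real Seiberg--Witten degree is $\pm3$. We take $E=E(\Sigma\#\bS)$. Parts (1) and (2) are geometric. For (3), we apply $K$-theory to the Bauer--Furuta map of the bundle. In \cite{Lin}, a stabilization multiplies the invariant by the Euler class of the sign representation. Here it multiplies the invariant by the $K$-theoretic Euler class $1-L$, where $L$ is the complexified tautological line bundle. Since $(1-L)^{2}=2(1-L)$, each stabilization costs only one factor of $2$. The order of $1-L$ in $K(\RP^{k})$ is $2^{\lfloor k/2\rfloor}$, so two more dimensions in the base pay for one more stabilization.

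This use of $K$-theory goes back to Furuta \cite{Fu}, and was adapted to real structures in \cite{Kato,KMT}. Obstructing a homotopy coherent action through its bundle over the classifying space is an idea of \cite{KPT0}. Miyazawa's degree is compared with equivariant Bauer--Furuta invariants in \cite{KPT}, which is the closest work to ours.

We stress what is not proved. The dimension of the base grows with $n$. So Theorem \ref{thm:main} gives neither a pair of closed simply connected 4-manifolds surviving one stabilization, nor a diffeomorphism of such a manifold surviving two. We also do not know whether, over a fixed $\RP^{k}$, some finite number of ordinary stabilizations makes $E$ and $E'$ isomorphic.

Section 2 sets up the $K$-theoretic invariant and recalls the results we need from real Seiberg--Witten theory. Section 3 contains the proofs, followed by a conditional strengthening of Theorem \ref{thm:psc}.

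\section{Background Knowledge}
\subsection{Background on $\Z/2$-equivariant $K$-theory}
Let $\Gamma=\{1,I\}$ be the group of order two, acting antipodally on $S^{k}$. Its representation ring is $R(\Gamma)=\Z[L]/(L^{2}-1)$, where $L$ is the sign character. We write $K_{\Gamma}$ for equivariant complex $K$-theory with compact supports \cite{Se}.

\begin{fact}[\cite{Ad}]\label{fact:RP}
The image of $1-L$ in $K_{\Gamma}(S^{k})=K(\RP^{k})$ has additive order $2^{\lfloor k/2\rfloor}$.
\end{fact}

Let $V$ and $W$ be real $\Gamma$-vector bundles over a locally compact $\Gamma$-space $B$. We identify $V\oplus V$ with $V_{\C}=V\otimes\C$, and write $\lambda_{V}$ for the Thom class of $V_{\C}$, represented by the Koszul complex. Let $f$ be an equivariant fiber-preserving map from an invariant open subset of $V$ to $W$, with compact zero set. The fiberwise product $f\times f$ also has compact zero set. Hence $(f\times f)^{*}\lambda_{W}$ extends by zero to a class in $K_{\Gamma}(V_{\C})$. By the Thom isomorphism, there is a unique $\alpha(f)\in K_{\Gamma}(B)$ with
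$$(f\times f)^{*}\lambda_{W}=\alpha(f)\,\lambda_{V}.$$
Adding a linear isomorphism $V'\to W'$ to $f$ does not change $\alpha(f)$, because its double is complex linear. Thus no framing of $V-W$ has to be chosen.

The next lemma is the usual character formula for the $K$-theoretic degree.

\begin{lem}\label{lem:char}
Let $B$ be a point and assume $\dim V^{\Gamma}=\dim W^{\Gamma}$. Put $b=\dim W-\dim V$, and let $d$ be the degree of $f^{\Gamma}$, defined up to sign. Then the character of $\alpha(f)$ takes the value $2^{b}d^{2}$ at $I$.
\end{lem}
\begin{proof}
Let $v$ and $w$ be the dimensions of the $(-1)$-eigenspaces of $V$ and $W$, so that $w-v=b$. The class $\lambda_{V}$ restricts on $V^{\Gamma}_{\C}$ to $(1-L)^{v}\lambda_{V^{\Gamma}}$, and similarly for $W$. The map $f^{\Gamma}\times f^{\Gamma}$ has degree $d^{2}$ for the complex orientations. Restricting the defining equation to $V^{\Gamma}_{\C}$ therefore gives
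$$\alpha(f)(1-L)^{v}=d^{2}(1-L)^{w}.$$
Now evaluate at $I$.
\end{proof}

The definition extends to Hilbert bundles. Let $F=l+c:\mathcal V\to\mathcal W$ be equivariant and fiber-preserving, with $l$ linear Fredholm and $c$ compact. Let $\mathcal U\subset\mathcal V$ be an invariant open set in which the zero set of $F$ is compact. Near this zero set, finite dimensional approximation \cite{BF,Sz} replaces $F$ by a map $f$ as above. It is unique up to homotopy and addition of linear isomorphisms. We put $\alpha(F,\mathcal U)=\alpha(f)$. As for the Leray--Schauder degree, we have the following properties.

\begin{fact}\label{fact:degree}\leavevmode
\begin{enumerate}
\item $\alpha$ is natural under proper equivariant maps of bases. It is invariant under homotopies whose total zero set in $\mathcal U\times[0,1]$ is compact.
\item $\alpha$ is unchanged when $\mathcal U$ is replaced by a smaller neighborhood of the zero set. If the zero set lies over an invariant open set $U\subset B$, then $\alpha$ is the extension by zero of the corresponding class in $K_{\Gamma}(U)$.
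\item Suppose that $\mathcal W=\mathcal W_{1}\oplus H$ with $H$ of finite rank, and that $F=(l_{1},h)$, where $l_{1}:\mathcal V\to\mathcal W_{1}$ is a linear isomorphism and $h$ is a section of $H$ with compact zero set. Then $\alpha=(h,h)^{*}\lambda_{H}$.
\end{enumerate}
\end{fact}

\subsection{The Bauer--Furuta Map for Real Families}
Let $X$ be a closed oriented simply connected 4-manifold. Let $\tau$ be an orientation-preserving involution whose fixed set contains a surface. A \emph{real spin$^{c}$ structure} is a spin$^{c}$ structure $\mathfrak s$ together with an antilinear involution $I$ of its spinor bundles $S^{\pm}$ that covers $\tau$ and is compatible with Clifford multiplication. See \cite{TW,Kato,KMT,Bar}. For an arbitrary metric $g$, the map $I$ carries spinors for $g$ to spinors for $\tau^{*}g$. We let $I$ act on imaginary-valued forms by $-\tau^{*}$.

\begin{defi}
The triple $(X,\tau,\mathfrak s)$ is \emph{admissible} if $c_{1}(\mathfrak s)^{2}=\sigma(X)$ and the intersection form is negative definite on the $(-1)$-eigenspace of $\tau^{*}$.
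\end{defi}

Fix an $I$-invariant connection $A_{0}$ on the determinant line bundle. Since $b_{1}(X)=0$, each metric $g$ determines a unique connection $A_{g}$ with harmonic curvature and $d^{*}(A_{g}-A_{0})=0$. Let $D_{g}$ be its Dirac operator. Let $h_{g}=F^{+}_{A_{g}}$, an element of the space $H^{+}_{g}$ of imaginary harmonic self-dual forms. The monopole map is
\begin{equation}\label{eq:sw}
F_{g}(a,\phi)=\big(d^{+}a+h_{g}-q(\phi),\ D_{g}\phi+\tfrac12a\cdot\phi\big).
\end{equation}
Here $a$ is a coclosed imaginary 1-form, $\phi$ is a positive spinor, and $q$ is the usual quadratic map. We use $L^{2}_{4}$ completions on the domain and $L^{2}_{3}$ completions on the target. The map $F_g$ is the sum of the Fredholm operator $(d^{+},D_{g})$ and a compact map. Its zero set is compact, uniformly over compact families of metrics. The involution $I$ intertwines $F_{g}$ and $F_{\tau^{*}g}$.

From now on the triple is admissible. Then $D_{g}$ has index zero, while $d^{+}$ is injective with cokernel $H^{+}_{g}$. If $g_{0}$ is a $\tau$-invariant metric, then $I$ acts as $-1$ on $H^{+}_{g_{0}}$. Consequently the restriction of $F_{g_{0}}$ to the $I$-fixed subspaces has index zero. The absolute value of its degree is independent of $g_{0}$. This is Miyazawa's invariant \cite{Mi}, which we denote by $|\deg(X,\tau,\mathfrak s)|$. We omit $\tau$ and $\mathfrak s$ when they are understood.

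\begin{ex}\label{ex:models}
If $X$ is spin, then $\tau$ lifts to an automorphism of order four of the spin structure. Composing it with the quaternion $j$ gives a real structure. This makes $\bS$ admissible, as well as any homotopy sphere with such an involution. Let $\bQ$ be $\CPb$ with complex conjugation, and with the real spin$^{c}$ structure whose first Chern class is a generator. It is also admissible.

Both $\bS$ and $\bQ$ have invariant metrics of positive scalar curvature, for which $h_{g}=0$. By the Weitzenb\"ock formula, the origin is the only zero of $F_{g}$ and $D_{g}$ is invertible. Hence $|\deg\bS|=|\deg\bQ|=1$.
\end{ex}

Each of our involutions has a marked two-dimensional component of its fixed set. For $\bS$ we mark one of the two fixed spheres. Connected sums are taken at points of the marked components. For sums with $\bS$, $\bP_{\pm}$ or $\bQ$, the result does not depend on local orientations of these components, since each model has an orientation-preserving symmetry reversing them.

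\begin{fact}[\cite{Mi}; see also \cite{Bar}]\label{fact:sum}
An equivariant connected sum of admissible triples is admissible, and $|\deg(X_{1}\#X_{2})|=|\deg X_{1}|\cdot|\deg X_{2}|$.
\end{fact}

\begin{fact}[\cite{Mi}]\label{fact:miy}
Let $\Sigma$ be the double cover of $S^{4}$ branched along the $0$-twist $1$-roll spin of the pretzel knot $P(-2,3,7)$, with its covering involution. Then $\Sigma$ is a homotopy sphere and $|\deg\Sigma|=3$.
\end{fact}

Finally, let $g=(g_{x})_{x\in S^{k}}$ be a continuous family of metrics on $X$ with
\begin{equation}\label{eq:eqv}
g_{-x}=\tau^{*}g_{x}.
\end{equation}
This is the same as a fiberwise metric on $E(X,\tau)$ over $\RP^{k}$. The maps $F_{g_{x}}$ form an equivariant map of Hilbert bundles over $S^{k}$. We denote its class by $\alpha(X,g)\in K_{\Gamma}(S^{k})$. In the same way, an invariant metric $g_{0}$ gives a class $\alpha(X)\in R(\Gamma)$.

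\begin{lem}\label{lem:const}
The class $\alpha(X,g)$ is the image of $\alpha(X)$. The character of $\alpha(X)$ takes the value $2^{b^{+}(X)}|\deg X|^{2}$ at $I$. Moreover, $H^{+}_{g}\otimes\C$ is equivariantly isomorphic to the sum of $b^{+}(X)$ copies of $L$.
\end{lem}
\begin{proof}
The metrics $(1-s)g_{x}+sg_{0}$ give an equivariant homotopy from $g$ to a constant family. This proves the last assertion, and also the first by Fact \ref{fact:degree}(1). The linear part of $F_{g_{0}}$ has real index $-b^{+}(X)$, and has index zero on the fixed subspaces. So the second assertion follows from Lemma \ref{lem:char}.
\end{proof}

\section{Proof of the Main Theorem}
\subsection{The Key Proposition}
An invariant metric of positive scalar curvature forces $|\deg X|=1$. A family satisfying \eqref{eq:eqv} forces the same equality up to a power of two.

\begin{pro}\label{pro:key}
Let $(X,\tau,\mathfrak s)$ be admissible, and put $b=b^{+}(X)$ and $d=|\deg X|$. If $E(X,\tau)$ has a fiberwise metric of positive scalar curvature over $\RP^{k}$, then
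$$2^{\lfloor k/2\rfloor+1}\ \text{ divides }\ 2^{b}(d^{2}-1).$$
In particular, if $d=3$ then $k\leq2b+5$.
\end{pro}
\begin{proof}
Let $g$ be the given family. We use $x\in S^{k}$ as a subscript in place of $g_{x}$. We first show that
\begin{equation}\label{eq:euler}
\alpha(X,g)=(1-L)^{b}\quad\text{in }K_{\Gamma}(S^{k}).
\end{equation}

Suppose $F_{x}(a,\phi)=0$. Since the scalar curvature is positive, the Weitzenb\"ock formula gives $\phi=0$. The forms $d^{+}a$ and $h_{x}$ are orthogonal, so both vanish, and therefore $a=0$. Thus the zero set of the family is
$$Z=\{(x,0,0)\mid h_{x}=0\}.$$
When $h_{x}=0$, the Weitzenb\"ock formula also shows that $D_{x}$ is injective. It has index zero, so it is invertible. Choose an invariant open set $U\subset S^{k}$ that contains $\{x\mid h_{x}=0\}$ and on whose closure $D_{x}$ is invertible. Then choose $\epsilon>0$ such that $\phi\mapsto D_{x}\phi+\frac12a\cdot\phi$ is invertible whenever $x\in U$ and $\|a\|<\epsilon$.

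On the open set $\mathcal U=\{x\in U,\ \|(a,\phi)\|<\epsilon\}$, consider the equivariant homotopy
$$F^{s}_{x}(a,\phi)=\big(d^{+}a+h_{x}-s\,q(\phi),\ D_{x}\phi+\tfrac s2a\cdot\phi\big),\qquad s\in[0,1].$$
At a zero, the second component forces $\phi=0$, and the first then forces $a=0$ and $h_{x}=0$. So the zero set is $Z$ for every $s$. The map $F^{0}$ is the sum of the section $h$ of $H^{+}$ and a linear isomorphism onto the orthogonal complement of $H^{+}$. By Fact \ref{fact:degree}, the class $\alpha(X,g)$ is the extension by zero of $(h,h)^{*}\lambda_{H^{+}}\in K_{\Gamma}(U)$.

The section $h$ is defined on all of $S^{k}$ and has no zeros outside $U$. So this extension is the pullback of $\lambda_{H^{+}}$ by a global section. Deforming that section to zero gives the Euler class of $H^{+}\otimes\C$, which is $(1-L)^{b}$ by Lemma \ref{lem:const}. This proves \eqref{eq:euler}.

Now put $\beta=\alpha(X)-(1-L)^{b}\in R(\Gamma)$. By Lemma \ref{lem:const} and \eqref{eq:euler}, it maps to zero in $K_{\Gamma}(S^{k})$. In particular it has rank zero, so $\beta=u(1-L)$ for an integer $u$. Evaluating at $I$ gives $2u=2^{b}(d^{2}-1)$. By Fact \ref{fact:RP}, $2^{\lfloor k/2\rfloor}$ divides $u$. When $d=3$, this says that $\lfloor k/2\rfloor\leq b+2$.
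\end{proof}

\subsection{Connected Sums with Miyazawa's Sphere}
Let $K=P(-2,3,7)\subset S^{3}$, with exterior $X_{K}$, meridian $\mu$ and Seifert longitude $\lambda$. Its double branched cover $Y$ is the Brieskorn sphere $\Sigma(2,3,7)$, up to orientation. Its $18$-surgery is a lens space \cite{FS}.

We use the following description of Litherland's twist-roll spins \cite{Lith}. Let $t$ be the class of the circle factor of $S^{3}\times S^{1}$. Let $c$ be a simple closed curve of class $\lambda+t$ on the torus $T=K\times S^{1}$. For $m\in\Z$, trivialize the normal bundle of $T$ along $c$ so that the pushoff of $c$ is
$$c_{m}=\lambda+t+m\mu.$$
Perform surgery on the pair $(S^{3}\times S^{1},T)$ along $c$ with this framing, replacing $S^{1}\times(B^{3},B^{1})$ by $D^{2}\times(S^{2},S^{0})$. The result is $(S^{4},F_{m})$, where $F_{m}$ is the $m$-twist $1$-roll spin of $K$. Other orientation conventions change only the signs of the twisting and rolling numbers, which will not matter.

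In the first homology of the exterior of $F_{m}$ we have $\lambda=0$ and $t=-m\mu$. So for $m=2r$, the double branched cover $\Sigma_{r}$ of $F_{2r}$ is obtained from $Y\times S^{1}$ by an equivariant surgery. The surgery curve is the lift $\tilde c$ of $c$, which lies on the fixed torus $\widetilde T$. The integer $r$ records the trivialization of the normal bundle of $\widetilde T$ along $\tilde c$. We have $\Sigma=\Sigma_{0}$.

The link between cyclic surgeries and twist-roll spins with group $\Z$ is classical. We need a smooth statement.

\begin{lem}\label{lem:unknot}
The knot $F_{18}$ is smoothly unknotted. Hence $\Sigma_{9}$ is $S^{4}$ with a linear involution.
\end{lem}
\begin{proof}
Write a neighborhood of $T$ as $S^{1}\times\nu(K)$, with the first factor in the direction $c_{m}$. The surgery takes place in $S^{1}\times B^{3}$, for a small ball $B^{3}\subset\nu(K)$ centered on $K$. Remove from $\nu(K)$ this ball and a thin neighborhood of the rest of $K$. What remains is a collar of $\partial\nu(K)$. Its inner boundary is a union of two meridional annuli $A_{1}$ and $A_{2}$, with $A_{1}\subset\partial B^{3}$. So the exterior of $F_{m}$ is
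$$(X_{K}\times S^{1})\cup_{S^{1}\times A_{1}}(D^{2}\times A_{1}).$$
Adding $D^{2}\times A_{2}\cong S^{1}\times B^{3}$ produces the filling $N_{m}$ of $X_{K}\times S^{1}$ by $D^{2}\times T^{2}$ that kills $c_{m}$. Thus the exterior of $F_{m}$ is the exterior of a loop of class $\mu$ in $N_{m}$. This class generates $H_{1}(N_{m})=\Z$.

The class $t$ is primitive in $H_{1}(T^{3})/\langle c_{m}\rangle$. So rotation of the circle factor extends to a free action on $N_{m}$, whose quotient is the $m$-surgery on $K$. For $m=18$ the quotient is a lens space, over which every circle bundle is flat. Hence $N_{18}=(S^{3}\times S^{1})/(\Z/18)$, where $\Z/18$ acts on $S^{1}$ through a character. This character is faithful, because $\pi_{1}(N_{18})$ is abelian and $H_{1}(N_{18})$ is torsion free. Therefore $N_{18}$ is the mapping torus of a rotation of $S^{3}$, and $N_{18}\cong S^{1}\times S^{3}$.

A loop generating $\pi_{1}(S^{1}\times S^{3})$ is isotopic to $S^{1}\times\{pt\}$. So the exterior of $F_{18}$ is $S^{1}\times B^{3}$, and $F_{18}$ bounds a 3-ball.
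\end{proof}

Ignoring the involutions, the next lemma is known. It follows from Kuhrman's observation that $\Sigma$ is a Gluck twist of $S^{4}$ (see \cite[Section 4]{JT}), and compare \cite{HuKM}. We need the equivariant form.

\begin{lem}\label{lem:cp2}
For either sign, $\Sigma\#\bP_{\pm}$ is equivariantly diffeomorphic to $\bP_{\pm}$, by an orientation-preserving diffeomorphism.
\end{lem}
\begin{proof}
Form $(Y\times S^{1})\#\bP_{\pm}$ at a point $p\in\widetilde T$. Let $c^{-}$ and $c^{+}$ be parallel copies of $\tilde c$ on $\widetilde T$, bounding an annulus that contains $p$. After the sum, they bound an annulus $A$ in the fixed torus $\widetilde T\#\mathbb{CP}^{1}$. The normal bundle of the fixed torus over $A$ has Euler number $\pm1$ relative to the product trivializations along $c^{-}$ and $c^{+}$.

Sliding $c^{-}$ across $A$ extends to an equivariant ambient isotopy. It carries $c^{-}$ with framing $r$ to $c^{+}$ with framing $r+\varepsilon$, where $\varepsilon=\pm1$ is independent of $r$. Surgery on these two framed curves gives
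$$\Sigma_{r}\#\bP_{\pm}\cong\Sigma_{r+\varepsilon}\#\bP_{\pm}$$
equivariantly. Hence $\Sigma_{0}\#\bP_{\pm}\cong\Sigma_{9}\#\bP_{\pm}$, and Lemma \ref{lem:unknot} finishes the proof.
\end{proof}

\begin{lem}\label{lem:s2s2}
Ignoring the involutions, $\Sigma\#(S^{2}\times S^{2})$ is diffeomorphic to $S^{2}\times S^{2}$.
\end{lem}
\begin{proof}
By Zeeman \cite{Ze}, the $7$-twist spun trefoil is fibered, with closed fiber $\Sigma(2,3,7)$ and closed monodromy a deck transformation of order seven. This transformation belongs to the Seifert circle action, so it is isotopic to the identity. Surgery on this 2-knot therefore gives $Y\times S^{1}$. Let $c'\subset Y\times S^{1}$ be the dual loop, chosen disjoint from $\tilde c$. The two surgeries on $c'$ give $S^{4}$ and the Gluck twist on a twist-spun knot. The latter is also $S^{4}$, by Gordon \cite{Go}.

The spin structure of $\Sigma$ restricts to the exterior of $\tilde c$, and then extends over $Y\times S^{1}$. Give $c'$ the framing for which this spin structure extends over the surgery. Let $M$ be the spin manifold obtained by surgery on both $\tilde c$ and $c'$. Surgering $\tilde c$ first exhibits $M$ as a surgery on a null-homotopic loop in $\Sigma$. Since $M$ is spin, $M\cong\Sigma\#(S^{2}\times S^{2})$. Surgering $c'$ first gives $M\cong S^{4}\#(S^{2}\times S^{2})$ in the same way.
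\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $E=E(\Sigma\#\bS)$, with the section given by a point of the marked fixed sphere. Its fiber is $S^{2}\times S^{2}$ by Lemma \ref{lem:s2s2}.

(1) Let $\Delta$ be the complement in $\Sigma$ of an invariant open ball centered at a fixed point. Then $E$ is obtained from $E'$ by replacing a linear disk bundle $E(D^{4})$ with $E(\Delta)$, along their common boundary. Consider the bundle over $\RP^{\infty}$ whose fiber consists of the homeomorphisms, from a fiber of $E(\Delta)$ to the corresponding fiber of $E(D^{4})$, that extend the given boundary identification. This fiber is nonempty by Freedman's theorem \cite{Fr}, and contractible by the Alexander trick. So the bundle has a section. Extending it by the identity gives a topological isomorphism $E\to E'$.

(2) By Lemma \ref{lem:cp2}, the involutions on $\Sigma\#\bS\#\bP_{\pm}$ and $\bS\#\bP_{\pm}$ are smoothly conjugate. So the associated bundles are smoothly isomorphic.

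(3) The $n$-fold stabilization of $E'$ is $E(\#^{n+1}\bS)$. The Gromov--Lawson construction \cite{GL}, performed at fixed points, is equivariant. It gives an invariant metric of positive scalar curvature on $\#^{n+1}\bS$, and hence a fiberwise one on this bundle.

The $n$-fold stabilization of $E$ is $E(X)$, where $X=\Sigma\#(\#^{n+1}\bS)$. By Example \ref{ex:models} and Facts \ref{fact:sum} and \ref{fact:miy}, $X$ is admissible with $b^{+}(X)=n+1$ and $|\deg X|=3$. By Proposition \ref{pro:key}, $E(X)$ has no fiberwise metric of positive scalar curvature over $\RP^{k}$ once $k\geq2n+8$. So the two bundles are not smoothly isomorphic over $\RP^{2n+8}$. \qed

\begin{rmk}
There is no conflict between (2) and Proposition \ref{pro:key}. The involution of $\bP_{\pm}$ acts trivially on cohomology, so it does not reverse any characteristic class. Hence $\bP_{\pm}$ has no real spin$^{c}$ structure.
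\end{rmk}

\subsection{Proof of Theorem \ref{thm:psc}}
The statement does not depend on the orientation, so assume $\sigma(X)\leq0$. Recall that $\CP\#2\CPb\cong(S^{2}\times S^{2})\#\CPb$. The hypotheses therefore give
$$X\cong\#^{b}(S^{2}\times S^{2})\,\#\,(\#^{e}\CPb),\qquad b+e\geq1.$$
By Lemma \ref{lem:cp2} or Lemma \ref{lem:s2s2}, the manifold underlying
$$\Sigma\,\#\,(\#^{b}\bS)\,\#\,(\#^{e}\bQ)$$
is diffeomorphic to $X$. So $X$ carries an admissible involution $\tau$ with $|\deg X|=3$, and $b^{+}(X)=b$.

Suppose that $\mathcal C\subset\Rp(X)$ is nonempty, $\tau$-invariant and $(2b+5)$-connected. Then there is a map $g:S^{2b+6}\to\mathcal C$ satisfying \eqref{eq:eqv}. It is built by induction: given $g$ on $S^{j-1}$ with $j\leq2b+6$, extend it over one hemisphere of $S^{j}$, and define it on the other by \eqref{eq:eqv}. This contradicts Proposition \ref{pro:key}. \qed

\subsection{A Conditional Strengthening}
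The proofs above do not decide whether $\Sigma$ is diffeomorphic to $S^{4}$. If it is, then the hypothesis of the next proposition holds. We do not prove that hypothesis here.

\begin{pro}
Suppose that the standard $S^{4}$ has a smooth involution whose fixed set is a 2-sphere and whose degree satisfies $|\deg|\neq1$. Let $X$ be $S^{4}$ or a manifold as in Theorem \ref{thm:psc}. Then some component of $\Rp(X)$ has nontrivial homotopy groups in infinitely many degrees.
\end{pro}
\begin{proof}
Denote the given involution by $\Sigma'$, and put $d=|\deg\Sigma'|$. Let $\mathfrak B=B\mathrm{Diff}_{\partial}(D^{4})$, with the $\Gamma$-action given by conjugation by $\mathrm{diag}(1,1,-1,-1)$. Boundary connected sum in the two fixed directions makes $\mathfrak B$ a connected, equivariant, homotopy commutative loop space. So the equivariant homotopy classes of maps $S^{\infty}\to\mathfrak B$ form an abelian group. Removing an invariant ball from $\Sigma'$ gives an element $y$ of this group, and $Ny$ corresponds to $\#^{N}\Sigma'$.

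The class $y$ is trivial on $S^{0}$. If a class is trivial on $S^{j-1}$, with $j\geq1$, then the obstruction to its triviality on $S^{j}$ is additive and lies in $H^{j}(\Gamma;\pi_{j}\mathfrak B)$. This group is annihilated by $2$. By induction, $2^{j}y$ is trivial on $S^{j}$.

Give $X$ the involution $X_{0}=(\#^{b}\bS)\#(\#^{e}\bQ)$, or the linear one if $X=S^{4}$. Choose an invariant metric $g_{0}\in\Rp(X)$. Let $X_{j}=X_{0}\#(\#^{2^{j}}\Sigma')$. Over $\RP^{j}$ the bundles $E(X_{j})$ and $E(X_{0})$ are isomorphic. So $E(X_{j})$ has a fiberwise metric of positive scalar curvature there, lying in the component of $g_{0}$ under this isomorphism.

Suppose that $\pi_{i}(\Rp(X),g_{0})=0$ for all $i\geq j$, for some $j\geq1$. Then this metric extends over every $\RP^{k}$. Proposition \ref{pro:key} now gives $|\deg X_{j}|=1$. But $|\deg X_{j}|=d^{2^{j}}\neq1$ by Fact \ref{fact:sum}.
\end{proof}

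\end{document}
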